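# Spin Transfer in the XXZ Chain and the Lévy Chentsov Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the magnetization carried across a bond of the quantum XXZ chain at infinite temperature, for every anisotropy $|\Delta|>1$. On the diffusive scale the spin pattern moves rigidly, and its displacement is a height difference in the field of a conserved density. This field converges to a Lévy Chentsov field. We deduce that the transferred magnetization, divided by $t^{1/4}$, converges to the conjectured non-Gaussian M-Wright law, and that the magnetization height converges in space and time to an iterated Brownian motion.

*Keywords:* XXZ chain, full counting statistics, M-Wright law, Lévy Chentsov field

*MSC 2020:* 82C10, 82C23, 60F05, 60G60

## 1 Introduction

The XXZ chain is a model of quantum spins $\frac12$ on the integers, with Hamiltonian
$$H=\sum_x h_x,\qquad h_x=\sigma_x^+\sigma^-_{x+1}+\sigma^-_x\sigma^+_{x+1}+\tfrac\Delta2\sigma_x\sigma_{x+1},$$
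where $\sigma_x=\sigma_x^z$. One asks for the law of the magnetization $\mathsf Q_t$ that crosses a bond up to time $t$. For $|\Delta|>1$ and zero mean magnetization, $t^{-1/4}\mathsf Q_t$ is conjectured to have the limiting density
$$q\mapsto\int_{\mathbb R}\frac{e^{-y^2/4D}}{\sqrt{4\pi D}}\,\frac{e^{-q^2/2|y|}}{\sqrt{2\pi|y|}}\,dy, \tag{1.1}$$
known as the M-Wright law.

Krajnik, Ilievski and Prosen [17] observed non-Gaussian transfer numerically in a classical magnet, and (1.1) was derived for a cellular automaton in [18]. For the quantum chain it was predicted by Gopalakrishnan, Morningstar, Vasseur and Khemani [12], and obtained from hydrodynamic assumptions by Yoshimura, Krajnik, Bastianello and Ilievski [23].

Microscopic quantum derivations are recent. Fujimoto et al. [9] treated impenetrable fermions. Ishiyama, Kurose, Fujimoto and Sasamoto [15] treated the folded chain, which is the limit $\Delta=\infty$, at infinite temperature. Both works rest on an exact spin–charge separation, which is absent at finite $\Delta$. The constant $D$ is expected to be the spin diffusion constant, predicted in [4, 13] and bounded below in [19].

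Here we prove (1.1) at infinite temperature for all $|\Delta|>1$. The guiding idea is due to Ferrari, Franceschini, Grevino and Spohn [7]. They write the displacement of a hard rod quasiparticle as a height difference in a field, and show that the field has Lévy Chentsov fluctuations. Ferrari and Olla [8] showed that hard rod fluctuations undergo rigid Brownian translations, and Aggarwal and Nicoletti [1] found a Lévy Chentsov field in the Toda lattice.

For the spin chain we first need a quantity that plays the role of length. We send an auxiliary spin $s/2$ through the chain, like the carrier of the box-ball system [21]. It produces one of the known quasilocal charges [14], which we split into two conserved densities $n^+$ and $n^-$. Their difference is the magnetization, up to a gradient. Up to errors exponentially small in $s$, they cannot pass through each other. Hence the spin pattern is at rest when position is measured by the amount of $n^-$, and its true displacement is a height difference for $n^-$.

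We do not evaluate $D$, and we do not treat finite temperatures or moments of order higher than two.

Section 2 contains the statements. Section 3 constructs the densities. Section 4 studies their height fields. Section 5 proves the rigid displacement and the limit laws.

## 2 Summary of main results

Let $\tau$ be the normalized trace, which is the infinite temperature state, and let $\mathcal M$ be the von Neumann algebra of the infinite chain in this state. Write $\|a\|_p=\tau(|a|^p)^{1/p}$, and $\|a\|$ for the operator norm. We denote by $a_x$ the translate of $a$, by $a(t)$ its Heisenberg evolution, and by $\dot a$ the time derivative in $L^2$. We call $a$ *centered* if $\tau(a)=0$.

A *conserved density* is a centered self-adjoint $p\in\mathcal M$ with a centered current $\jmath\in\mathcal M$, so that $\dot p_x=\jmath_{x-1}-\jmath_x$. Its *height field* is
$$\mathsf H[p](t,x):=\sum_{0<y\le x}p_y-\int_0^t\jmath_x(r)\,dr .$$
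For $x<0$ the sum means $-\sum_{x<y\le0}$, and real $x$ are rounded down. The spin is a conserved density with current $i[h_x,\sigma_{x+1}]$. Put $\mathsf H:=\mathsf H[\sigma]$, and let $J_x(t)$ be the time integral of the spin current.

Self-adjoint fields $F^T$ *converge* in the states $\omega_T$ to a random field $F$ if, as $T\to\infty$,
$$\omega_T\bigl(e^{i\theta_1F^T(z_1)}\cdots e^{i\theta_nF^T(z_n)}\bigr)\to\mathbb E\,e^{i\sum_j\theta_jF(z_j)}$$
for all $n$, all real $\theta_j$ and all points $z_j$. The state is $\tau$ unless specified.

Given a finite measure $\mu$ of compact support, let
$$\mathrm d\bigl((t,x),(t',x')\bigr):=\int|x-x'-v(t-t')|\,\mu(dv).$$
This is the mass, under $dy\,\mu(dv)$, of the lines $r\mapsto y+vr$ that separate the two points. The *Lévy Chentsov field* of $\mu$ is the centered Gaussian field that vanishes at the origin and whose increments have variance $\mathrm d$.

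Section 3 defines a conserved density $p^{s,-}$ for each integer $s\ge1$. In all statements $|\Delta|>1$.

**Theorem 2.1** (Lévy Chentsov field). *For each $s$ there is a finite measure $\mu_s$ of compact support such that $T^{-1/2}\mathsf H[p^{s,-}](Tt,Tx)$ converges to the Lévy Chentsov field of $\mu_s$. The limit*
$$D:=\frac12\lim_{s\to\infty}\int|v|\,\mu_s(dv)$$
*exists, and $0<D<\infty$.*

The transferred magnetization is defined by two measurements. In the open chain on $[-n,n]$, measure $\mathsf M=\sum_{0<x\le n}\sigma_x$ at times $0$ and $t$. If the initial state $\omega$ is diagonal in the spins $\sigma_x$, the difference of the outcomes has characteristic function
$$\omega\bigl(e^{i\theta\mathsf M(t)}e^{-i\theta\mathsf M}\bigr). \tag{2.1}$$
As $n\to\infty$ we have $\mathsf M(t)-\mathsf M\to J_0(t)$ in norm, so (2.1) converges locally uniformly. Let $\mathsf Q_t$ have the limiting law.

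**Theorem 2.2** (M-Wright law). *In the state $\tau$, the variable $t^{-1/4}\mathsf Q_t$ converges in distribution to the law (1.1), with $D$ as in Theorem 2.1. Moreover $t^{-1/2}\tau(J_0(t)^2)\to\sqrt{4D/\pi}$.*

The space-time version allows a magnetization profile. Let $\mathsf m$ be piecewise continuous and bounded, with compact support, and define
$$\omega_T:=\tau(\varrho\,\cdot),\qquad\varrho:=\prod_x\bigl(1+T^{-1/4}\mathsf m(x/\sqrt T)\,\sigma_x\bigr).$$
Let $B_{\mathsf m}(x)$ be a standard two-sided Brownian motion plus $\int_0^x\mathsf m$. Let $\beta_t$ be an independent Brownian motion of variance $2Dt$.

**Theorem 2.3** (Iterated Brownian motion). *In the states $\omega_T$, the field $T^{-1/4}\mathsf H(Tt,\sqrt Tx)$, $t\ge0$, $x\in\mathbb R$, converges to*
$$B_{\mathsf m}(x-\beta_t),$$
*and $T^{-1/4}\mathsf Q_T$ converges in distribution to $-B_{\mathsf m}(-\beta_1)$. If $\mathsf m=0$, the covariances of the field converge as well.*

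By the last assertion, the spin correlation smeared on the scale $\sqrt T$ tends to the heat kernel with diffusivity $D$. This identifies the constant in (1.1).

Rotating the even spins by $\pi$ about the $z$ axis and taking complex conjugates changes the dynamics at $\Delta$ into that at $-\Delta$, and fixes every $\sigma_x$. We therefore assume $\Delta=\cosh\eta$ with $\eta>0$, and put $\gamma=\sinh\eta$.

## 3 Carriers and conserved densities

The constants $C,c>0$ do not depend on $s$ or on the scale parameters. We write $A\lesssim B$ for $A\le Cs^CB$. Put $\nabla f(x)=f(x+1)-f(x)$ and $a[f]=\sum_xf(x)a_x$. The *tent* of width $\ell$ is $g(x)=(1-|x-\ell|/\ell)_+$.

**Fourier decomposition.** Let $\mathcal M_I$ be the algebra of the spins in $I$, and $E_x$ the trace preserving conditional expectation onto $\mathcal M_{(-\infty,x]}$. Put $P_x=E_x-E_{x-1}$ and $\mathcal K_x=P_xL^2$. This space is spanned by the Pauli strings that end at $x$.

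By [20], martingale differences satisfy
$$\Bigl\|\sum_xm^x\Bigr\|_p^2\le C_p\sum_x\|m^x\|_p^2,\qquad2\le p<\infty. \tag{3.1}$$
Separating even and odd $x$ extends (3.1) to $m^x\in\mathcal K_x\oplus\mathcal K_{x+1}$.

The map $a\mapsto\hat a(k):=\sum_xe^{ikx}P_0a_x$ is unitary from the centered part of $L^2$ onto $L^2([-\pi,\pi],\frac{dk}{2\pi};\mathcal K_0)$. It sends $a[f]$ to $\hat f\hat a$, where $\hat f(k)=\sum_xf(x)e^{-ikx}$.

Local observables are analytic vectors for $[H,\cdot]$ and for its half-chain version [3, Theorem 6.2.4], so they form a core for each. Only the two bonds touching $x$ can map $\mathcal K_x$ out of itself, and they do so into $\mathcal K_{x\pm1}$. Hence
$$\widehat{a(t)}(k)=e^{it\mathcal L_k}\hat a(k),\qquad\mathcal L_k=\mathcal L_0+(e^{-ik}-1)\mathcal T+(e^{ik}-1)\mathcal T^*,$$
with $\mathcal L_0$ self-adjoint and $\mathcal T$ bounded. In particular,
$$\|e^{it\mathcal L_k}-e^{it\mathcal L_{k'}}\|\le C|t|\,|k-k'|. \tag{3.2}$$
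For a conserved density $p$ and $X(t)=\int_0^t\jmath_0(r)\,dr$ we have
$$(e^{ik}-1)\widehat{X(t)}(k)=(e^{it\mathcal L_k}-1)\hat p(k). \tag{3.3}$$

**The Lax matrix.** The carrier space is $V=\mathbb C^{s+1}$, with basis $|w\rangle$, $w=-\frac s2,\dots,\frac s2$, and $W|w\rangle=w|w\rangle$. On $V\otimes\mathbb C^2$ let $S=W+\sigma/2$. Let $F$ exchange $|w,\uparrow\rangle$ and $|w+1,\downarrow\rangle$, and vanish on the two remaining basis vectors. With $\Lambda=\eta(s+1)/2$, define
$$c^\pm=\frac{e^{\pm\eta S}}{2\sinh\Lambda},\qquad\mathsf a=c^+-c^-,\qquad\mathsf b=\sqrt{1-\mathsf a^2},\qquad\mathbb L(z)=\frac{\sinh(z+\eta\sigma S)}{\sinh\Lambda}+\mathsf bF .$$
We regard $\mathsf a$ and $\mathsf b$ as functions of $S$. The matrix $\mathbb L$ is the usual spin $s/2$ Lax matrix, with spectral parameter shifted by $\eta/2$. On Lax matrices, a subscript indicates the site and a superscript the copy of $V$.

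We use two standard forms of the Yang–Baxter equation. The first is the derivative of the $RLL$ relation at equal parameters [6]:
$$[h_1,\mathbb L_2\mathbb L_1]=\gamma(\mathbb L_2\mathbb L_1'-\mathbb L_2'\mathbb L_1). \tag{3.4}$$
The second is Jimbo's formula [16]. With $\tilde{\mathbb L}(z)=e^{zW}\mathbb L(z)e^{-zW}$,
$$\begin{gathered}\check R(z-z')\,\tilde{\mathbb L}^{(2)}(z)\tilde{\mathbb L}^{(1)}(z')=\tilde{\mathbb L}^{(2)}(z')\tilde{\mathbb L}^{(1)}(z)\,\check R(z-z'),\\ \check R(z)=\sum_{j=0}^s\ \prod_{l=1}^j\frac{\sinh(l\eta+z)}{\sinh(l\eta-z)}\ \Gamma_j .\end{gathered} \tag{3.5}$$
Here $\Gamma_j$ are the orthogonal projections onto the irreducible $U_q(sl_2)$ components of $V\otimes V$, with $q=e^\eta$.

For real $u$ put $r_u=(1+\sin^2(u/2)/\sinh^2\Lambda)^{1/2}$ and
$$L(u):=r_u^{-1}e^{-iu\sigma/4}\,\mathbb L(iu/2)\,e^{-iu\sigma/4}.$$
Define $K(u)$ in the same way from $\mathbb L'$. Then (3.4) holds with $L(u),K(u)$ in place of $\mathbb L,\mathbb L'$.

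A computation in each eigenspace of $S$ shows that $L(u)$ is unitary, that $L:=L(0)=\mathsf a\sigma+\mathsf bF$ is self-adjoint, and that
$$r_uL(u)=L+\sigma c^-(1-e^{-iu\sigma}),\qquad r_uK(u)=c^++c^-e^{-iu\sigma}. \tag{3.6}$$
It also shows that $\det\mathbb L(z)$ is proportional to $\sinh^{s+2}(z+\Lambda)\sinh^s(z-\Lambda)$. Taking logarithmic derivatives,
$$\tau(K(u)L(u)^*)\ \text{ and }\ \tau(L(u)^*\partial_uL(u))\ \text{ are constant in $u$ up to }O(e^{-2\Lambda}). \tag{3.7}$$

**The carrier.** A carrier that comes from far to the left is a function of the spins it has met. The proof adapts the asymptotic completeness argument of [11, 22].

**Lemma 3.1.** *There are trace preserving unital $*$-homomorphisms $\pi_x:\mathrm{End}\,V\to\mathcal M_{(-\infty,x]}$, covariant under translations, spin flip and rotations about the $z$ axis, such that*
$$\pi_x(A)=(\pi_{x-1}\otimes\mathrm{id}_x)(L(A\otimes1)L).$$

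*Proof.* Let $U=L_0L_{-1}\cdots L_{1-n}$ and $A^{(n)}=U^*AU$, and let $\tau_V$ be the normalized partial trace over $V$. The sequence $\tau_VA^{(n)}$ is a bounded martingale. Call its limit $\pi_0(A)$. All claims follow once $\|A^{(n)}-\tau_VA^{(n)}\|_2\to0$.

Expand $L(A\otimes1)L=\sum_j\Phi_j(A)\otimes\sigma^j$ in the Pauli basis. Then $\Psi(Z)=\sum_j\Phi_j^*Z\Phi_j$ is a positive unital map on the operators of the Hilbert space $\mathrm{End}\,V$. If $Z_0$ is the projection onto the identity matrix, then
$$\|\tau_VA^{(n)}\|_2^2=\langle A,\Psi^n(Z_0)A\rangle .$$
The operator $Y=1-\lim_n\Psi^n(Z_0)$ is fixed by $\Psi$ and satisfies $0\le Y\le\|Y\|(1-Z_0)$. Applying $\Psi^n$ gives $Y\le\|Y\|Y$. So either $Y=0$, as desired, or $\|Y\|=1$ and some $A\neq0$ has $\tau_VA^{(n)}=0$ for all $n$.

We exclude the second case. A long string of up spins drives any carrier state to $|s/2\rangle$, because $\mathsf b>0$ off the two extreme vectors. This applies to $U^*$ too. Thus, for any unit $\psi\in V$, there are spin vectors $\chi_n$ with
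$$U^*(\psi\otimes\uparrow^n)=|s/2\rangle\otimes\chi_n+o(1).$$
Feeding the carrier $\uparrow^n$ and then $\chi_n$ therefore prepares $\psi$, up to $o(1)$, from any initial state. Hence $\langle\psi,A\psi\rangle=0$ for all $\psi$, and $A=0$. ∎

Put $W_x=\pi_x(W)$. Let $\mathcal B_x$ be the algebra generated by the range of $\pi_x$ and the local observables to the right of $x$. We identify it with the tensor product of these two algebras.

For $O\in\mathcal M_{(x,y]}$ define $\alpha(O)=U^*OU\in\mathcal B_x$, where $U=L_y\cdots L_{x+1}$. This does not depend on the interval. The map $\alpha$ is a trace preserving homomorphism, and $\alpha(\mathcal M_{(x,y]})$ commutes with $\mathcal B_y$.

A *cell observable* at $x$ is an element of $\mathcal B_{x-1}$ that involves only the carrier and the sites $x,x+1$, and commutes with $W_{x-1}+(\sigma_x+\sigma_{x+1})/2$. Functions of $W_x$ are examples. So are the images at $x$ of
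$$n^\pm:=c^\pm L,\qquad n:=n^++n^-,\qquad\lambda(u):=L\,L(u).$$
From the definitions and $2\mathsf aL=\sigma+L\sigma L$,
$$\tau(n^\pm)=\rho:=\frac{\coth\Lambda}{2(s+1)},\qquad n_x^+-n_x^-=\sigma_x+W_{x-1}-W_x. \tag{3.8}$$
Define
$$p^{s,\pm}:=n^\pm_0/\rho-1,\qquad j_x^\pm:=-i\bigl[h_x\pm\tfrac\gamma2\sigma_x,\,n_x^\pm\bigr]\in\mathcal K_x\oplus\mathcal K_{x+1}.$$

**Lemma 3.2** (Conservation laws). *We have*
$$\alpha(h_x)=h_x+\gamma(n_x-n_{x+1}), \tag{3.9}$$
*and $\alpha$ commutes with the time derivative on local observables. There are centered cell observables $M_x(u)$, smooth in $u$ uniformly in $s$, with*
$$\dot\lambda_x=M_x\lambda_x-\lambda_xM_{x-1},\qquad\lambda_x=1+iun^-_x+O(u^2),\qquad M_x=-iuj_x^-+O(u^2). \tag{3.10}$$
*In particular $p^{s,\pm}$ is a conserved density with current $j^\pm/\rho$.*

*Proof.* Equation (3.9) is (3.4) at $z=0$. Put $H_y=\gamma n_y+\sum_{z\ge y}h_z$, so that $H_y-H_{y+1}=\alpha(h_y)$. For $O\in\mathcal B_x$, the commutator $[H_y,O]$ is therefore the same for all $y\le x$. For local $O'$ and $y$ far to the left,
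$$\tau(O[H,O'])=\tau(O[H_y,O'])=-\tau([H_y,O]O').$$
Local observables form a core, so $\dot O=i[H_x,O]$. Writing $H_x=\sum_{x\le z<y}\alpha(h_z)+H_y$ with $y$ large shows that $\alpha$ commutes with the derivative.

Now work in $\mathcal B_0$, where $\lambda_2\lambda_1=L_1L_2L_2(u)L_1(u)$. Let $d_x$ be the image of $n-LK(u)L(u)^*L$. Using (3.4) at $0$ and at $u$,
$$(h_1+\gamma n_1)\lambda_2\lambda_1=\gamma d_2\lambda_2\lambda_1+\lambda_2\lambda_1\bigl(h_1+\gamma L_1(u)^*K_1(u)\bigr).$$
Multiply on the right by $\lambda_1^*$, and use $\lambda_1L_1(u)^*K_1(u)\lambda_1^*=n_1-d_1$. Since $\dot\lambda_2=i[\gamma n_1+h_1+h_2,\lambda_2]$, we get the first identity of (3.10) with
$$M_x=i\bigl(h_x-\lambda_xh_x\lambda_x^*+\gamma d_x-\gamma\tau(d_x)\bigr). \tag{3.11}$$
By (3.6), at $u=0$ we have $\partial_u\lambda=in^-$, and $\partial_ud=-\frac i2[\sigma,n^-]$ up to a scalar. This gives the expansions. Differentiating in $u$ gives $\dot n^-_x=j^-_{x-1}-j^-_x$, and spin flip gives the same for $n^+$. ∎

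**Sums of cell observables.** For a family $a=(a^y)$ put $|a|_r=(\sum_y\|a^y\|^r)^{1/r}$.

**Lemma 3.3.** *(a) A centered cell observable $a$ at $0$ satisfies $\sum_x\|P_xa\|\lesssim\|a\|$. In particular $\hat a$ is continuous.*

*(b) Let $a^y$ be centered cell observables at $y$, finitely many of them nonzero. Then*
$$a^y=m^y+\varphi^{y-1}-\varphi^y,$$
*where $\varphi^y$ is a function of $W_y$, $m^y$ is a cell observable with $E_{y-1}m^y=0$, and $|m|_r+|\varphi|_r\lesssim|a|_r$ for $r=1,2$. Hence $\|\sum_ya^y\|_4\lesssim|a|_2$.*

*(c) Let $a,b$ be centered cell observables at $0$ for carriers $s,s'$ with $|s-s'|\le1$. If $|f|\le1$ and $f$ is supported in a square of side $C\ell$, then $\|\sum_{x,y}f(x,y)a_xb_y\|_2\lesssim\ell\,\|a\|\,\|b\|$.*

*Proof.* The observable $E_{-1}a$ lies in the range of $\pi_{-1}$ and commutes with $W_{-1}$, so it is a function of $W_{-1}$. Further, $E_{x-1}\varphi(W_x)=(\mathsf P\varphi)(W_{x-1})$, where $\mathsf P$ is the symmetric birth and death chain with
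$$\mathsf P(w,w\pm1)=\tfrac12\mathsf b(w\pm\tfrac12)^2.$$
Its jump probabilities are at least $(1-e^{-2\eta})/2$, and it holds with probability at least $\frac12$ at the endpoints. So its absolute spectral gap is at least $c/s^2$, and
$$\|E_{-r}a\|\le Cs\,e^{-cr/s^2}\|a\|.$$
This gives (a). For (b) take $\varphi^y=\sum_{z>y}E_ya^z$, and use Young's inequality and (3.1).

By (a), it suffices to prove (c) for bounded $a,b\in\mathcal K_0$. The terms $a_x\sum_{y<x}f(x,y)b_y$ are orthogonal, each with $L^2$ norm at most $C\sqrt\ell\,\|a\|\|b\|$. The part $y>x$ is symmetric, and the diagonal has $O(\ell)$ terms. ∎

**The single file property.** Call $n^+,j^+$ *upper*, and call $n^-,j^-,\lambda(u)-1,M(u)$ *lower*.

**Lemma 3.4.** *The product, in either order, of an upper and a lower observable at equal or adjacent sites has norm at most $Ce^{-cs}$. If they belong to carriers $s,s'$ with $|s-s'|=1$, the same bound holds in $L^2$.*

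*Proof.* We may assume $s$ large. Let $G^\pm=\mathbb 1\{\pm W_0\ge3s/8\}$. By (3.6), (3.7) and (3.11), each observable is, up to $O(e^{-2\Lambda})$, a bounded sum of products with one factor $c^+$ (upper) or $c^-$ (lower). The other factors are bounded and change $W$ by a bounded amount. So does the passage from $W_x$ to $W_{x+1}$. Near the origin we thus have
$$\|a-G^\pm aG^\pm\|\le Ce^{-cs},$$
with $+$ for upper and $-$ for lower $a$. Since $G^+G^-=0$, the first claim follows.

For the second, let $\Omega$ be the projection onto the spin configurations for which $\Sigma_m=\sum_{-m<y\le0}\sigma_y$ reaches $\lfloor s/4\rfloor$ before $-\lfloor s/4\rfloor$. It suffices to show that $\tau((1-\Omega)G^+)$ and $\tau(\Omega G^-)$ are exponentially small for both carriers. The four cases are alike, and we treat the first.

Because $S$ is conserved, each matrix element of a product $L_0\cdots L_{1-m}$ is a single product of entries of $L$. So $\tau((1-\Omega)G^+)$ is a probability for a stationary classical chain. In this chain the $\sigma_y$ are fair signs. Given $w_{y-1}=w$, one has $w_y=w$ with probability $\mathsf a(w+\sigma_y/2)^2$, and $w_y=w+\sigma_y$ otherwise.

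Run the chain backwards from $w_0\ge3s/8$. From the state $w$, the quantity $\Xi_m=\Sigma_m+w_{-m}-w_0$ moves by $\pm1$ with probability $\frac12\mathsf a(w\pm\frac12)^2$, and otherwise stays. For $w>0$ we have $\mathsf a(w+\frac12)\ge e^\eta\mathsf a(w-\frac12)\ge0$. Hence $e^{-2\eta\Xi_m}$ is a supermartingale until $w_{-m}\le0$.

With probability at least $1-e^{-\eta s/5}$, then, $\Xi_m>-s/10$ up to that time. On this event $\Sigma_m>-s/10-s/8$ throughout, and $\Sigma_m>3s/8-s/10$ at the end. So $\Omega$ occurs. ∎

**Ordered products.** The next lemma controls commutators uniformly in the length of the interval.

**Lemma 3.5** (Locality). *Let $(u_y)_{x<y\le z}$ be monotone with $|u_y|\le\bar u$. Then $\lambda_z(u_z)\cdots\lambda_{x+1}(u_{x+1})$ lies within $Cs\bar u$, in norm, of each of the algebras $\mathcal M_{(x,z]}$ and $\alpha(\mathcal M_{(x,z]})$. Also, $\sum_{x<y\le z}n_y^-$ lies within $Cs$ of $\mathcal M_{(x,z]}$.*

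*Proof.* The matrix $\check R(iu/2)$ is unitary, with $u$-derivative $O(s)$. Conjugating $\mathbb L$ by $e^{i\theta\sigma/2}$ is the same as conjugating it by $e^{-i\theta W}$. So (3.5) gives a unitary $R(u)$ on $V\otimes V$, with $R(0)=1$ and $\|R'(u)\|\le Cs$, such that
$$L^{(2)}(u)L^{(1)}=R(u)\,L^{(2)}L^{(1)}(u)\,R(u)^*.$$
Let $U_u=L_z(u_z)\cdots L_{x+1}(u_{x+1})$, and let $U$ be the same product with zero parameters. Multiply the last identity over the sites, then delete the factors $R(u_{y+1})^*R(u_y)$ and the two end factors. This gives
$$\bigl\|U^{(2)*}U_u^{(2)}-U_u^{(1)}U^{(1)*}\bigr\|\le Cs\bar u.$$
Taking the normalized trace over either copy of $V$, we see that $U^*U_u$ and $U_uU^*$ both lie within $Cs\bar u$ of $\mathcal M_{(x,z]}$. The product in the statement equals $U^*U_u=U^*(U_uU^*)U$, which proves the first claim. For the second, take $u_y=u$ and differentiate at $u=0$. ∎

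## 4 Height fields and line measures

Put $X^{s,\pm}(t):=-\mathsf H[p^{s,\pm}](t,0)$. We will use, for self-adjoint $a$ and $b$, the Duhamel bounds
$$\|e^{ia}-e^{ib}\|_2\le\|a-b\|_2,\qquad\|e^{i(a+b)}-e^{ia}e^{ib}\|_2\le\tfrac12\|[a,b]\|_2. \tag{4.1}$$

**Static fields.** A *static field* is a finite sum $\zeta=\sum_ja^j[f_j(\cdot/T)]$, where the $f_j\in C_c^\infty$ are real and the $a^j$ are local, centered, self-adjoint and commute with the total spin. By (3.1), $\|\zeta\|_4=O(\sqrt T)$.

Static fields divided by $\sqrt T$ converge jointly to Gaussian variables with the limiting covariances. This is the quantum central limit theorem [10], whose proof for a trace is short. The commutator of two static fields is $O(\sqrt T)$ in $L^2$, so (4.1) reduces the claim to a single field. Cut $\mathbb Z$ into blocks of length $T^{1/4}$ and drop the terms that meet two blocks, at a cost $o(\sqrt T)$ in $L^2$. What remains is a sum of commuting independent variables of size $O(T^{1/4})$, and Lindeberg's theorem applies.

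**The Euler scale.** Let $\mathcal P$ be the projection onto $\ker\mathcal L_0$, let $\mathcal V=\partial_k\mathcal L_k|_{k=0}$, and put $A=\mathcal P\mathcal V\mathcal P$. The following is a form of hydrodynamic projection; compare [5].

**Lemma 4.1.** *If $\mathcal L_0\psi=0$, then $e^{iTt\mathcal L_{\kappa/T}}\psi\to e^{i\kappa tA}\psi$ as $T\to\infty$.*

*Proof.* We may replace $T\mathcal L_{\kappa/T}$ by $G=T\mathcal L_0+\kappa\mathcal V$. The difference of the two sides is then
$$i\kappa\int_0^te^{i(t-r)G}(1-\mathcal P)\mathcal Ve^{i\kappa rA}\psi\,dr .$$
Approximate $(1-\mathcal P)\mathcal Ve^{i\kappa rA}\psi$ uniformly in $r$ by a step function with values of the form $\mathcal L_0\chi$. Since $\mathcal L_0\chi=T^{-1}G\chi+O(1/T)$, each step contributes $O(1/T)$. ∎

**Proposition 4.2** (Convergence of the height field). *Fix $p=p^{s,\pm}$, and let $\mu$ be the spectral measure of $A$ in the vector $\hat p(0)$. For every $(t,x)$ and $\delta>0$ there is a static field $\zeta$ with*
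$$\limsup_{T\to\infty}T^{-1/2}\|\mathsf H[p](Tt,Tx)-\zeta\|_2<\delta .$$
*The field $T^{-1/2}\mathsf H[p](Tt,Tx)$ converges, together with its covariances, to the Lévy Chentsov field of $\mu$.*

*Proof.* By (3.3) and continuity, $\mathcal L_0\hat p(0)=0$. Call $\kappa\mapsto T^{-1}\hat a(\kappa/T)\mathbb 1\{|\kappa|\le\pi T\}$ the *profile* of $a$. Its norm in $L^2(\mathbb R,\frac{d\kappa}{2\pi};\mathcal K_0)$ is $T^{-1/2}\|a\|_2$.

By (3.3) and Lemma 4.1, the profile of $\mathsf H[p](Tt,Tx)$ tends to
$$\frac{1-e^{-i\kappa(x-tA)}}{i\kappa}\,\hat p(0). \tag{4.2}$$
It is dominated by a multiple of $\min(1,1/|\kappa|)$, so it converges in $L^2$. By the spectral theorem, the squared distance between two functions (4.2) is $\mathrm d((t,x),(t',x'))$.

For local $a\in\mathcal K_0$ and $f\in C_c^\infty$, the profile of $a[f(\cdot/T)]$ tends to $a\int f(y)e^{-i\kappa y}dy$. These limits span a dense subspace, which gives an approximating sum. Take its self-adjoint part and average over rotations about the $z$ axis. Both operations are $L^2$ contractions that fix $\mathsf H[p]$, so the result is the required $\zeta$. The Gaussian limit follows from (4.1). ∎

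**Changing the carrier.** The single file property forces all the height differences $X^{s,\pm}$ to agree.

**Proposition 4.3.** *For $|s-s'|\le1$ and $t\ge1$,*
$$\|X^{s,+}(t)-X^{s',-}(t)\|_2\lesssim\sqrt t\,\bigl(e^{-cs}+t^{-1/12}\bigr).$$

*Proof.* Let $p=p^{s,+}$ and $p'=p^{s',-}$, with currents $\jmath$ and $\jmath'$, and put $b=\jmath-\jmath'$. Let $g$ be the tent of width $\ell$, and consider
$$\mathsf B=\sum_{y\le x}g(x)g(y)\,p_xp'_y .$$
This is a cut-off version of the bilocal operators of [2]. Summation by parts gives
$$\begin{aligned}\dot{\mathsf B}={}&\sum_x\bigl(g(x+1)^2\jmath_xp'_{x+1}-g(x)^2p_x\jmath'_x\bigr)\\&+\sum_{y\le x}\nabla g(x)g(y)\jmath_xp'_y+\sum_{y<x}g(x)\nabla g(y)p_x\jmath'_y .\end{aligned}$$
By Lemma 3.4, the products $\jmath_x(1+p'_{x+1})$ and $(1+p_x)\jmath'_x$ are exponentially small in $L^2$. Together with Lemma 3.3(c), this gives
$$\|\mathsf B\|_2\lesssim\ell,\qquad\|\dot{\mathsf B}+b[g^2]\|_2\lesssim1+\ell e^{-cs}. \tag{4.3}$$

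Take $R=\min(e^{cs},\sqrt t)$, with $c$ as in (4.3), and $\ell=\lceil R^{4/3}\rceil$. Put
$$f(k)=\Bigl\|\frac1R\int_0^Re^{ir\mathcal L_k}\hat b(k)\,dr\Bigr\|_2 .$$
By (3.2), $f$ has Lipschitz constant $\lesssim R$. Integrate (4.3) over $[0,R]$ and apply Plancherel's identity. Since $g^2$ and $\nabla(g^2)$ have $\ell^2$ norms of order $\ell^{1/2}$ and $\ell^{-1/2}$, we get
$$f(0)\lesssim\frac{\sqrt\ell}R+\frac1{\sqrt\ell}+\sqrt\ell\,e^{-cs}+\frac R\ell\lesssim R^{-1/3}.$$

Let $X=X^{s,+}(t)-X^{s',-}(t)$. Cutting $[0,t]$ into intervals of length $R$ gives $\|\hat X(k)\|_2\lesssim tf(k)+R$. For $|k|\le R^{1/3}/t$ this is $\lesssim tR^{-1/3}$, because $t\ge R^2$. For the other $k$, (3.3) and Lemma 3.3(a) give $\|\hat X(k)\|_2\lesssim1/|k|$. Integrating over $k$, we obtain $\|X\|_2^2\lesssim tR^{-1/3}$. ∎

*Proof of Theorem 2.1.* The first assertion is contained in Proposition 4.2. That proposition also gives
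$$\lim_{t\to\infty}t^{-1/2}\|X^{s,\pm}(t)\|_2=\bigl\||A|^{1/2}\hat p^{s,\pm}(0)\bigr\|_2 .$$
By Proposition 4.3 these numbers have a common finite limit as $s\to\infty$, which is $\sqrt{2D}$. It remains to prove $D>0$.

Let $q_x=i[h_{x-2},h_{x-1}]\in\mathcal K_x$ be the energy current, so that $\dot h_x=q_{x+1}-q_{x+2}$. The total energy current commutes with $H$ [24], so $\mathcal L_0q_0=0$. Put $j=j^++j^-$.

Differentiating (3.9) in time shows that $\alpha(q_x)-q_x-\gamma(j_{x-2}-j_{x-1})$ does not depend on $x$. Being centered and translation invariant, it vanishes. Thus
$$\alpha(q_2+q_3)=q_2+q_3+\gamma j_0-\gamma j_2 .$$
The map $\alpha$ preserves the $L^2$ norm, and $j_0$ is orthogonal to the other terms on the right. Taking norms, we find for $s\ge2$
$$\langle q_0,\hat j(0)\rangle=\tau((q_2+q_3)j_2)=\gamma\|j_0\|_2^2\ge\gamma\|P_0j_0\|_2^2=\gamma^3\tau(\mathsf a^2\mathsf b^2)\ge c/s .$$
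The last bound comes from the eigenspace $S=(s-1)/2$.

Pair (3.3) with $q_0$, take the Euler limit by Lemma 4.1, and differentiate at $t=0$. This gives $\langle q_0,A\hat p^{s,\pm}(0)\rangle=\rho^{-1}\langle q_0,\hat j^\pm(0)\rangle$. Since $\rho\le C/s$,
$$c\le\sum_\pm\bigl|\langle q_0,A\hat p^{s,\pm}(0)\rangle\bigr|\le\bigl\||A|^{1/2}q_0\bigr\|_2\sum_\pm\bigl\||A|^{1/2}\hat p^{s,\pm}(0)\bigr\|_2 .$$
Letting $s\to\infty$ gives $D>0$. ∎

## 5 Spin limit theorems

From now on $T$ is large, $s=\lceil\log^2T\rceil$ and $p=p^{s,-}$. Thus $\lesssim$ hides powers of $\log T$. A quantity is *negligible* if it is smaller than every power of $1/T$, as $e^{-cs}$ is.

**The contracted coordinate.** Take integers $\ell,N$ and a wave number $k$ with
$$T\le\ell\le N\le2T^2,\qquad T^{-2}\le|k|\le sT^{-1/2}.$$
Define
$$\phi(y)=\min\bigl(1,(1+y/N)_+\bigr),\qquad\mathsf Y=\sum_{y<0}\phi(y)p_y,\qquad v^k=\sigma_0e^{ik\mathsf Y}\in\mathcal K_0 .$$
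The operator $x+\mathsf Y_x$ is the position of $x$ measured by the amount of $n^-$, with a cutoff at distance $N$. It corresponds to the contraction map for hard rods. We show that the Fourier modes of the spin in this coordinate are almost conserved.

The exponential is not easy to differentiate in time, so we replace it by an ordered product. Put $u=k/\rho$ and $u_y=u\phi(y)$, and let
$$\Pi_y=\lambda_y(u_y)\Pi_{y-1},\qquad\Pi_y=1\ \text{ for }y\le-N .$$

**Lemma 5.1.** *For a family $a$ as in Lemma 3.3(b),*
$$\Bigl\|\sum_y\bigl(\Pi_{y-1}^*a^y\Pi_{y-1}-a^y\bigr)\Bigr\|_4\lesssim|k|\,|a|_2 . \tag{5.1}$$
*For $x\le2N$,*
$$\Bigl\|\Pi_x-\exp\Bigl(i\sum_{y\le x}u_yn^-_y\Bigr)\Bigr\|_2\lesssim k^2\sqrt N. \tag{5.2}$$

*Proof.* Write $\Sigma(a)=\sum_y\Pi_{y-1}^*a^y\Pi_{y-1}$. Lemma 3.3(b) gives
$$\Sigma(a)=\Sigma(m)+\Sigma(\tilde a),\qquad\tilde a^y=\lambda_y(u_y)^*\varphi^y\lambda_y(u_y)-\varphi^y .$$
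By (3.1), $\|\Sigma(m)\|_4\lesssim|a|_2$. The family $\tilde a$ is of the same kind as $a$, and $|\tilde a|_2\lesssim|k||a|_2$. Iterating, we get $\|\Sigma(a)\|_4\lesssim|a|_2$, and hence $\|\Sigma(\tilde a)\|_4\lesssim|k||a|_2$.

Next, $\sum a^y=\sum m^y$. Since $m^y\in\mathcal B_{y-1}$, Lemma 3.5 gives
$$\|\Pi_{y-1}^*m^y\Pi_{y-1}-m^y\|\lesssim|k|\,\|m^y\|.$$
Another use of (3.1) proves (5.1).

For (5.2), replace $u_y$ by $\theta u_y$, $0\le\theta\le1$, for which (5.1) still holds. Then
$$\partial_\theta\Pi_x=i\Pi_x\sum_{y\le x}u_y\,\Pi^*_{y-1}n^-_y(\theta u_y)\Pi_{y-1},\qquad n^-(u):=-i\lambda(u)^*\partial_u\lambda(u).$$
We have $n^-(u)=n^-+O(u)$, and by (3.7) its trace is $\rho$ up to a negligible error. By (5.1) and Lemma 3.3(b), the sum differs from $\sum_{y\le x}u_yn_y^-$ by $\lesssim k^2\sqrt N$ in $L^2$. Duhamel's formula concludes. ∎

**Proposition 5.2** (Conserved modes). *For $0\le t\le T$,*
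$$\|(e^{it\mathcal L_k}-1)v^k\|_2\lesssim\frac T\ell+\frac{|k|T}{\sqrt\ell}+\frac{|k|\ell}{\sqrt N}+k^2\sqrt N .$$

*Proof.* Let $g$ be the tent of width $\ell$. Put $\nu_x=(\lambda_x(u)-1)/(iu)$ and
$$\Theta=\sum_xg(x)(n_x^+-\nu_x)\Pi_{x-1}=\sum_xg(x)n_x^+\Pi_{x-1}+\frac1{iu}\sum_x\nabla g(x)\Pi_x . \tag{5.3}$$

*Step 1: the value of $\Theta$.* By (3.8), $n^+_x-\nu_x=\sigma_x+W_{x-1}-W_x+O(u)$. Summing the $W$ terms by parts,
$$\Theta=\sum_xg(x)(\sigma_x+a_x)\Pi_{x-1}+O(s),$$
where $a$ is a cell observable with $\|a\|\lesssim|k|$. Since $\tau(\nu)=\rho+O(u)$, we can write $a=z\nu+a'$ with $a'$ centered and $|z|+\|a'\|\lesssim|k|$.

The term $z\nu$ telescopes as in (5.3) and contributes $\lesssim1$. By Lemma 3.3(b), applied to $g(x)a'_x$, the term $a'$ contributes
$$\sum_xm^x\Pi_{x-1}+\sum_x\varphi^x(\Pi_x-\Pi_{x-1}),$$
which is $\lesssim|k|\sqrt\ell+k^2\ell$ in $L^4$. Therefore
$$\Bigl\|\Theta-\sum_xg(x)\sigma_x\Pi_{x-1}\Bigr\|_4\lesssim1+k^2\ell,\qquad\|\Theta\|_4\lesssim\sqrt\ell .$$

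For $0<x<2\ell$ we have $|\phi(y)-\phi(y-x)|\le2\ell/N$. So, for a real constant $x_0$,
$$\Bigl\|\sum_{y<x}u_yn_y^--k(x_0+x+\mathsf Y_x)\Bigr\|_2\lesssim|k|\ell/\sqrt N.$$
Terms $\sigma_xO^x$ with $O^x\in\mathcal M_{(-\infty,x)}$ are orthogonal. With $f(x)=g(x)e^{ikx}$, the bound (5.2) now gives
$$\|e^{-ikx_0}\Theta-v^k[f]\|_2\lesssim1+\sqrt\ell\,\bigl(k^2\sqrt N+|k|\ell/\sqrt N\bigr). \tag{5.4}$$

*Step 2: the derivative of $\Theta$.* By (3.10), for $x\ge0$,
$$\dot\Pi_x=M_x(u)\Pi_x+\Pi_x\mathcal E,\qquad\mathcal E=\sum_{y<0}\Pi_y^*\bigl(M_y(u_y)-M_y(u_{y+1})\bigr)\Pi_y .$$
The sum has $N$ nonzero terms. Each has the form $\Pi_{y-1}^*a^y\Pi_{y-1}$, with $a^y$ a centered cell observable of norm $\lesssim|k|/N$. Thus $\|\mathcal E\|_4\lesssim|k|/\sqrt N$, by (5.1) and Lemma 3.3(b).

Differentiating (5.3),
$$\begin{aligned}\dot\Theta={}&\sum_x\nabla g(x)\Bigl(j_x^++\frac{M_x\lambda_x}{iu}\Bigr)\Pi_{x-1}+\Theta\mathcal E\\&+\sum_x\Bigl(g(x+1)\,j_x^+(\lambda_x-1)+g(x)\,n_x^+M_{x-1}\Bigr)\Pi_{x-1}.\end{aligned}$$
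The second line is negligible by Lemma 3.4. The bracket in the first line equals $j_x^+-j_x^-+O(u)$. By (3.1) and Hölder's inequality,
$$\|\dot\Theta\|_2\lesssim\ell^{-1/2}+|k| . \tag{5.5}$$

*Step 3: conclusion.* By Plancherel's identity and (3.2),
$$\|g\|_{\ell^2}\,\|(e^{it\mathcal L_k}-1)v^k\|_2\le\|v^k[f](t)-v^k[f]\|_2+CT\|\nabla g\|_{\ell^2}.$$
Insert (5.4) and (5.5), and use $\ell^{-1/2}\le CT/\ell$. ∎

A first consequence is that, for $t\le T$ and all $k\in[-\pi,\pi]$,
$$\|\widehat{J_0(t)}(k)\|_2\lesssim\min\bigl((T/|k|)^{1/3},\,1/|k|\bigr),\qquad\|J_0(t)\|_2^2\lesssim\sqrt T. \tag{5.6}$$
Indeed, for $T^{-2}\le|k|\le T^{-1/2}$ take $\ell=N=\lceil(T/|k|)^{2/3}\rceil$. Then the bound of Proposition 5.2 and $\|v^k-\sigma_0\|_2$ are both $\lesssim(k^2T)^{1/3}$, and (3.3) applies. For the other $k$ use the trivial bound $C\min(T,1/|k|)$.

**Rigid displacement.** Fix $t\in[0,1]$ and $\delta\in(0,1)$. Summing Proposition 4.3 over the carriers between a fixed $s_0$ and $s$ gives
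$$\limsup_{T\to\infty}T^{-1/2}\|X^{s,-}(Tt)-X^{s_0,-}(Tt)\|_2\le Ce^{-cs_0}. \tag{5.7}$$
By Proposition 4.2 there is therefore a static field $\zeta$ with
$$\limsup_{T\to\infty}T^{-1/2}\|X^{s,-}(Tt)-\zeta\|_2<\delta. \tag{5.8}$$

Let $m=\lfloor T^{0.9}\rfloor$. Remove from $\zeta$ the terms that meet $[-m,2m]$. Let $\xi$ be the integer part of the result, set to zero where its modulus exceeds $m/2$. By (3.1), $\|\xi-\zeta\|_2=o(\sqrt T)$. The operator $\xi$ commutes with the spins in $[-m,2m]$ and is independent of them. So $\mathsf H(0,x-\xi)$ is well defined for $0\le x\le m$.

**Proposition 5.3** (Rigid displacement). *With $C$ independent of $\delta$ and $\zeta$,*
$$\limsup_{T\to\infty}\frac1{m\sqrt T}\sum_{x=1}^m\|\mathsf H(Tt,x)-\mathsf H(0,x-\xi)\|_2^2\le C\delta .$$

*Proof.* In this proof $\lesssim$ may depend on $\delta$ and $\zeta$. Let $f_k(x)=e^{ikx}\mathbb 1\{1\le x\le m\}$ and $Z^k=\sigma[f_k]$. Take $\ell=\lceil T^{1.1}\rceil$ and $N=\lceil T^{1.3}\rceil$. In the first two steps, $T^{-0.55}\le|k|\le\delta^{-1}T^{-1/2}$.

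*Step 1: localization.* The bound of Proposition 5.2 is $\lesssim T^{-0.05}$. Also $\|v^k-v^{k'}\|_2\lesssim|k-k'|T^{0.65}$. Hence
$$\|(e^{iTt\mathcal L_{k'}}-1)v^k\|_2\lesssim T^{-0.05}\qquad\text{for }|k'-k|\le T^{-0.7}.$$
Outside this range $|\hat f_k(k')|^2$ has mass $O(T^{0.7})$. By Plancherel's identity,
$$\|v^k[f_k](Tt)-v^k[f_k]\|_2\lesssim\sqrt m\,T^{-0.05}.$$
For $1\le x\le m$ we have $\|\mathsf Y_x-\mathsf Y\|_2\lesssim\sqrt m$. By orthogonality, $v^k[f_k]$ is then within $\lesssim|k|m\lesssim\sqrt m\,T^{-0.05}$ of $Z^ke^{ik\mathsf Y}$. Thus
$$\bigl\|Z^k(Tt)-Z^ke^{ik\mathsf Y}e^{-ik\mathsf Y(Tt)}\bigr\|_2\lesssim\sqrt m\,T^{-0.05}. \tag{5.9}$$

*Step 2: the phase is a height difference.* We have $\rho\dot{\mathsf Y}=j^-[\nabla\phi]-j^-_{-1}$, and $\|j^-[\nabla\phi]\|_2\le CN^{-1/2}$. Hence
$$\mathsf Y(Tt)=\mathsf Y-X^{s,-}(Tt)+o(\sqrt T)\qquad\text{in }L^2.$$

Cut $\mathbb Z$ into blocks $I$ of length $m$, one of which ends at $-1$. In $\mathsf Y$, replace $\phi$ by a constant on each block, and $\sum_{y\in I}p_y$ by its conditional expectation onto $\mathcal M_I$. Call the result $\mathsf Y'$. By Lemmas 3.3(b) and 3.5,
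$$\|\mathsf Y-\mathsf Y'\|_2\lesssim m/\sqrt N+N/m\lesssim T^{0.4}.$$

Let $\zeta'$ be $\zeta$ without the $O(T/m)$ terms that meet two blocks. Then $[\mathsf Y',\zeta']$ is a sum of $O(T/m)$ independent centered terms. By Hölder's inequality each is $\lesssim m$ in $L^2$, so $\|[\mathsf Y',\zeta']\|_2\lesssim T^{0.95}$. Now (4.1) and (5.8) give, for large $T$,
$$\bigl\|e^{ik\mathsf Y}e^{-ik\mathsf Y(Tt)}-e^{ik\xi}\bigr\|_2\le2\delta|k|\sqrt T .$$
For $\|O\|\le2$ we have $\|Z^kO\|_2\le\|Z^k\|_8\|O\|_{8/3}\le C\sqrt m\,\|O\|_2^{3/4}$. Combining this with (5.9),
$$\|Z^k(Tt)-Z^ke^{ik\xi}\|_2^2\le Cm\bigl(T^{-0.09}+(\delta|k|\sqrt T)^{3/2}\bigr). \tag{5.10}$$

*Step 3: from modes to heights.* Put $J'_x=\mathsf H(0,x)-\mathsf H(0,x-\xi)$ and
$$\mathsf R(k)=\sum_{x=1}^me^{ikx}\bigl(J_x(Tt)-J'_x\bigr).$$
The sum in the statement equals $\int\|\mathsf R(k)\|_2^2\,\frac{dk}{2\pi}$.

Consider first $|k|\le T^{-0.55}$. Conditioning on $\xi$ gives $\|\sum_xf_k(x)J_x'\|_2^2\le m\|\xi\|_2^2\lesssim mT$. By (5.6) and Fubini's theorem,
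$$\int_{|k|\le T^{-0.55}}\Bigl\|\sum_xf_k(x)J_x(Tt)\Bigr\|_2^2dk\lesssim m\,T^{2/3}\,T^{-0.55/3}.$$
So this range contributes $o(m\sqrt T)$.

For the other $k$ we sum by parts, using
$$J_{x-1}(Tt)-J_x(Tt)=\sigma_x(Tt)-\sigma_x,\qquad J'_{x-1}-J'_x=\sigma_{x-\xi}-\sigma_x.$$
This gives
$$(e^{ik}-1)\mathsf R(k)=Z^k(Tt)-Z^ke^{ik\xi}+\text{boundary terms}.$$
The boundary terms are unimodular multiples of $J_0(Tt)$ and $J_m(Tt)$, and sums of $|\xi|$ spins with unimodular coefficients. By (5.6) they are $\lesssim T^{1/4}$ in $L^2$. They therefore contribute $\lesssim T^{1.05}$, which is $o(m\sqrt T)$.

By (5.10), the main term contributes at most $Cm(T^{0.46}+\delta\sqrt T)$ on $T^{-0.55}\le|k|\le\delta^{-1}T^{-1/2}$. For larger $|k|$ its $L^2$ norm is at most $2\sqrt m$, and it contributes at most $Cm\delta\sqrt T$. ∎

**The limit laws.**

*Proof of Theorem 2.3.* Fix points $(t_j,x_j)$, $1\le j\le n$. By rescaling $T$ we may assume $t_j\le1$. Put $y_j=\lfloor\sqrt Tx_j\rfloor$, and construct $\xi_j$ as above for the time $t_j$.

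By Proposition 5.3, there is an $x$ in the middle third of $[1,m]$ at which the squared errors at the points $(Tt_j,x+y_j)$ add up to at most $Cn\delta\sqrt T$. Translate by $-x$, and keep the name $\xi_j$ for the translated operators. They involve no spin in $[-m,m]$, and
$$\|\mathsf H(Tt_j,y_j)-\mathsf H(0,y_j-\xi_j)\|_2^2\le Cn\delta\sqrt T. \tag{5.11}$$

The norm $\|\varrho\|_2$ is bounded in $T$. By (4.1) and (5.11), the ordered characteristic function of the rescaled field is within $O(\sqrt\delta)$ of
$$\mathbb E\ \tau\Bigl(\prod_jF_j^T(\xi_j/\sqrt T)\Bigr),\qquad F_j^T(z)=\exp\bigl(i\theta_jT^{-1/4}\mathsf H(0,y_j-\sqrt Tz)\bigr). \tag{5.12}$$
Here $\mathbb E$ averages over independent signs $\sigma_y$, $|y|\le m$, with means $T^{-1/4}\mathsf m(y/\sqrt T)$, and $\tau$ acts on the other sites. By the theorems of Donsker and Skorokhod we may assume that, almost surely, $F_j^T(z)\to\exp(i\theta_jB_{\mathsf m}(x_j-z))$ locally uniformly.

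By the central limit theorem for static fields, the $\xi_j/\sqrt T$ converge to a centered Gaussian vector $(\beta^\delta_j)$. This convergence extends to ordered products of bounded continuous functions. To see this, approximate each function boundedly and locally uniformly by trigonometric polynomials, and use tightness. Hence (5.12) tends to
$$\mathbb E\exp\Bigl(i\sum_j\theta_jB_{\mathsf m}(x_j-\beta^\delta_j)\Bigr),$$
with $\beta^\delta$ independent of $B_{\mathsf m}$. By (5.7), (5.8) and Proposition 4.2, the covariances of $\beta^\delta$ tend to $2D\min(t_i,t_j)$ as $\delta\to0$. This proves the convergence of the field.

The operators $T^{-1/4}\mathsf H(0,y_j-\xi_j)$ are bounded in $L^4$. So for $\mathsf m=0$ their covariances converge, and (5.11) transfers this to the field.

Finally take the single point $(1,0)$ and put $J'=-\mathsf H(0,-\xi)$. Each local term used to build $\xi$ commutes with the total spin and lies on one side of the origin. So $J'$ commutes with $\mathsf M$ in every sufficiently long chain, and
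$$e^{i\theta(\mathsf M+J')}e^{-i\theta\mathsf M}=e^{i\theta J'} .$$
By (2.1), (4.1) and (5.11), the characteristic function of $T^{-1/4}\mathsf Q_T$ at $\theta$ is within $C|\theta|\sqrt\delta$ of $\omega_T(e^{i\theta T^{-1/4}J'})$. We computed the limit of the latter above. Letting $\delta\to0$ completes the proof. ∎

*Proof of Theorem 2.2.* Take $\mathsf m=0$ in Theorem 2.3. Given $\beta_1=y$, the variable $-B_0(-\beta_1)$ is centered Gaussian with variance $|y|$. Its density is therefore (1.1), and its variance is $\mathbb E|\beta_1|=\sqrt{4D/\pi}$. ∎
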